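# Pseudo-isotopy implies isotopy for smooth orientable 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smoothly pseudo-isotopic diffeomorphisms of a closed orientable 3-manifold are isotopic. Kwasik and Schultz showed that the corresponding topological statement is false. We also determine when the twist along the summing sphere of $M\#-M$ extends smoothly over $M^\circ\times I$. As an application, we find closed orientable 3-manifolds $M$ for which $S^1\times M$ has exotic smooth structures. There can be arbitrarily many of these, all with positive scalar curvature. The obstruction is a sign, obtained by comparing the Seiberg–Witten equations twisted by two flat $\mathrm{Pin}(2)$-bundles that agree on a cover of odd degree.

## 1. Introduction

Two diffeomorphisms $f,g$ of a closed manifold $M$ are *smoothly pseudo-isotopic* if $f\sqcup g$ extends to a diffeomorphism of $M\times I$. They are *topologically pseudo-isotopic* if it extends to a homeomorphism. A classical theorem of Cerf [8] says that smooth pseudo-isotopy implies isotopy for simply connected manifolds of dimension at least five. When $M$ has dimension three, this is the most basic case of the problem of extending a diffeomorphism over a 4-manifold.

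That problem motivated the work of Ray and Ruberman [24] on four-dimensional versions of Dehn's lemma. If a sphere or torus in $\partial W$ bounds a smooth ball or solid torus in $W$, then twists along it extend over $W$. They showed that the converse fails for tori, so an obstruction to embedding need not be an obstruction to extending. Here we obstruct the extension of twists directly, and solve the smooth extension problem for orientable products. Closed manifolds are assumed connected, and $M^\circ$ is $M$ with an open ball removed.

**Theorem 4.4.** *Smoothly pseudo-isotopic diffeomorphisms of a closed orientable 3-manifold are isotopic.*

For irreducible 3-manifolds, homotopy already implies isotopy; see [2] for a survey. The difficulty comes from sums involving *metacyclic prism manifolds*. These are the spherical space forms whose fundamental group is not cyclic but has cyclic Sylow 2-subgroup. Hendriks [16] proved that the twist along a sphere cutting off such a summand is homotopic to the identity. Friedman and Witt [13] proved that it need not be isotopic to the identity. Kwasik and Schultz [19] then showed that these twists give counterexamples to the topological version of Theorem 4.4. As far as we know, the smooth question has been open since then, even for a sum of two prism manifolds.

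Several examples in [24] are built from $M^\circ\times I$. For this manifold we obtain the following.

**Corollary 4.5.** *Let $M$ be a closed oriented 3-manifold. The twist along the summing sphere of $M\#-M$ extends to a diffeomorphism of $M^\circ\times I$ if and only if every prime summand of $M$ is a lens space or $S^1\times S^2$.*

The difference between the two categories persists in closed 4-manifolds.

**Theorem 5.2.** *There is a sum $M_0$ of two metacyclic prism manifolds with the following properties.*

1. *For every closed oriented 3-manifold $M'$, the manifold $S^1\times(M_0\#M')$ has a smooth structure that is not diffeomorphic to any product of a circle with a 3-manifold.*
2. *For every $r\ge1$, the manifold $S^1\times\#^rM_0$ has at least $r+1$ pairwise non-diffeomorphic smooth structures, each admitting positive scalar curvature.*

We know of no earlier example in the literature of an exotic $S^1\times M$ with $M$ closed and orientable. Ours are mapping tori of sphere twists. The theorem of Kwasik and Schultz is used only to identify their homeomorphism type.

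The equations we use are Nakamura's $\mathrm{Pin}^-(2)$-monopole equations [22]. Miyazawa [21] used the absolute value of the degree of the closely related Real Seiberg–Witten map to find exotic projective planes; see also [3]. For the manifolds in Theorem 5.2(2) that absolute value is always one. Our main observation is that the signs of two such degrees can be compared when the underlying flat bundles agree on a cover of odd degree. On $S^1\times Y$, with $Y$ a metacyclic prism manifold, the relative sign detects the spin structure along the circle.

Kronheimer and Mrowka [18] used the two spin structures on a mapping torus to detect a twist one dimension higher. Our excision argument adapts the rotation method of [10, §7.1] and [4]. Eta invariants of space forms were applied to positive scalar curvature in [6]. Finally, Theorem 4.4 concerns only the ends of a pseudo-isotopy: the space of pseudo-isotopies of a 3-manifold can be disconnected [17].

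## 2. A sign from the Seiberg–Witten equations

In this section $X$ is a closed smooth 4-manifold with a spin structure $\mathfrak s$. A spin structure includes a choice of orientation.

We first recall some degree theory [5]. Let $D$ be a real Fredholm operator of index zero. An *orientation* of $D$ is an equivalence class of finite rank operators $J$ with $D+J$ invertible, where $J\sim J'$ if $(D+J)^{-1}(D+J')$ has positive determinant. Orientations form a double cover of the space of such operators, so they can be transported along paths. They can also be added under direct sum and conjugated by isomorphisms. An invertible operator has the *canonical* orientation $J=0$.

Let $\mathcal N$ be a compact continuous map such that $D+\mathcal N$ has no zeros on the boundary of a bounded open set. Its degree on that set is the Leray–Schauder degree of $(D+J)^{-1}(D+\mathcal N)$. The degree changes sign with the orientation and is multiplicative under direct sum. It is invariant under homotopies with no zeros on the boundary, provided the orientation is transported along the homotopy.

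The spinor bundles $S^\pm$ of $X$ are quaternionic. Hence $\mathrm{Pin}(2)=S^1\cup jS^1$ acts on them, commuting with Clifford multiplication by real forms. It acts on $i\mathbb R$ through $\mathrm{Pin}(2)/S^1=\{\pm1\}$. The quadratic map $q\colon S^+\to i\Lambda^+$ of Seiberg–Witten theory is equivariant. We normalize it by $\langle q(\psi)\cdot\psi,\psi\rangle=\frac12|\psi|^4$.

Twisting by a homomorphism $\rho\colon\pi_1X\to\mathrm{Pin}(2)$ gives real bundles $S^\pm_\rho$, a Dirac operator $D_\rho$, and a flat real line bundle $\ell$ with fibre $i\mathbb R$. If $E_\rho$ is the flat quaternionic line bundle of $\rho$, then $S_\rho^\pm=S^\pm\otimes_{\mathbb H}E_\rho$.

Call $\rho$ *admissible* if $H^*(X;\ell)=0$. In that case the double cover defined by $\ell$ has the same real cohomology as $X$ and twice the signature. So $\sigma(X)=0$, and $D_\rho$ has index zero. Moreover $d^*+d^+$ is invertible on $\ell$-valued 1-forms. We may therefore define
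$$\mathcal F_\rho\colon W^{1,6}(S^+_\rho)\to L^6(S^-_\rho),\qquad \mathcal F_\rho(\psi)=D_\rho\psi+a\cdot\psi,$$
where $a$ is the unique solution of $d^*a=0$, $d^+a=q(\psi)$. The nonlinear term is cubic. It is compact because the inclusion $W^{1,6}\subset C^0$ is compact.

**Lemma 2.1.** *If $\rho$ is admissible, the zeros of $\mathcal F_\rho$ form a bounded set, and there is a unique orientation $\mathfrak o_\rho$ of $D_\rho$ for which $\mathcal F_\rho$ has positive degree on large balls. This orientation varies continuously with the metric. If the scalar curvature is positive, then $D_\rho$ is invertible and $\mathfrak o_\rho$ is canonical.*

*Proof.* For later use, fix a smooth function $\beta\colon X\to[0,1]$ and consider the equations
$$D_\rho\psi+\beta a\cdot\psi=0,\qquad d^*a=0,\qquad d^+a=\beta q(\psi).\tag{1}$$
Solutions are smooth by elliptic regularity. Since $d^+(\beta a)=\beta^2q(\psi)+(d\beta\wedge a)^+$, the Weitzenböck formula gives
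$$\Delta|\psi|^2+\big(\tfrac12\mathrm{scal}-c_0|d\beta||a|\big)|\psi|^2+\beta^2|\psi|^4\le0.\tag{2}$$
Here $\Delta=d^*d$, and $c_0$ is a universal constant.

Take $\beta=1$. The maximum principle gives $|\psi|^2\le\max(0,-\frac12\min\mathrm{scal})$. Elliptic estimates then bound $\psi$ in $W^{1,6}$, uniformly over compact families of metrics. Since $\mathcal F_\rho$ is an odd map, Borsuk's theorem shows that its degree on a large ball is odd, and in particular nonzero. This defines $\mathfrak o_\rho$, and homotopy invariance gives continuity.

If $\mathrm{scal}>0$, the only zero is $\psi=0$. The derivative there is $D_\rho$, which is invertible by the Lichnerowicz formula. The degree in the canonical orientation is therefore $1$. ∎

We next compare these orientations for two representations. For odd $m\ge3$, let $Q=Q_{4m}\subset\mathrm{Pin}(2)$ be the group of order $4m$ generated by $e^{2\pi i/m}$ and $j$. Let $\rho_1\colon Q\to\mathrm{Pin}(2)$ be the inclusion. Let $\rho_0$ be the retraction onto $\langle j\rangle$ that kills $e^{2\pi i/m}$. The two give the same line bundle $\ell$.

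Put $K=S^7/Q$, where $S^7\subset\mathbb H^2$, and let $E_0,E_1$ be the flat quaternionic line bundles on $K$ defined by $\rho_0,\rho_1$. Fix an embedded circle $c\subset K$ representing $j$. Since $\rho_0(j)=\rho_1(j)$, the two flat $\mathrm{Pin}(2)$-bundles are identified over $c$.

**Lemma 2.2.** *For some odd $k$ there is an isomorphism of $\mathrm{Sp}(k)$-bundles $\Theta\colon E_0^{\oplus k}\to E_1^{\oplus k}$ that restricts to the given identification over $c$.*

*Proof.* The bundles $E_0$ and $E_1$ become isomorphic on the $m$-fold cover $S^7/\langle j\rangle$. The stable transfer followed by the covering projection multiplies homology by $m$, so it is a 2-local equivalence. Hence $[E_1]-[E_0]$ has odd order in $KSp(K)$.

Choose an odd $k\ge3$ that annihilates this class. Then $E_0^{\oplus k}$ and $E_1^{\oplus k}$ are stably isomorphic. They are isomorphic because $\dim K\le4k+2$. As $\mathrm{Sp}(k)$ is connected and simply connected, any isomorphism can be deformed to the given one over $c$. ∎

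Fix $k$ and $\Theta$ once for each $m$. Let $\nabla_s$, $0\le s\le1$, be the linear path of connections on $E=E_0^{\oplus k}$ from its flat connection to the pullback under $\Theta$ of the flat connection on $E_1^{\oplus k}$. This path is constant over $c$.

Let $\varphi\colon\pi_1X\to Q$ be admissible. It is induced by a smooth map $u\colon X\to K$, which is unique up to homotopy because $S^7$ is 6-connected. Write $D_i=D_{\rho_i\varphi}$ and $\mathfrak o_i=\mathfrak o_{\rho_i\varphi}$. The connections $u^*\nabla_s$ give a path $\mathbf D_s$ of real Dirac operators on $S^+\otimes_{\mathbb H}u^*E$, running from $D_0^{\oplus k}$ to $D_1^{\oplus k}$. Define
$$\varepsilon(X,\mathfrak s,\varphi)=\begin{cases}+1&\text{if transport along }\mathbf D_s\text{ takes }\mathfrak o_0^{\oplus k}\text{ to }\mathfrak o_1^{\oplus k},\\-1&\text{otherwise.}\end{cases}$$

By Lemma 2.1 this sign is constant along paths of metrics. Along a homotopy of $u$, parallel transport identifies the flat bundles and hence the maps $\mathcal F_{\rho_i\varphi}$, so the sign is again constant. Thus $\varepsilon$ is a diffeomorphism invariant of the triple $(X,\mathfrak s,\varphi)$.

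The following excision property allows us to compute it.

**Proposition 2.3.** *Let $X=A\cup_NV$ and $Z=A\cup_NC$ be closed spin 4-manifolds with maps to $K$ inducing admissible homomorphisms. Suppose that the spin structures and the maps agree on $A$, and that $V$ and $C$ map into $c$. Suppose that $X$ and $Z$ have metrics that agree on $A$ and are products near $N$, and that $Z$ has positive scalar curvature. Assume that either*

*(a) $H^*(N;\ell)=0$, or*

*(b) $X$ also has positive scalar curvature.*

*Then $\varepsilon(X)=\varepsilon(Z)$.*

*Proof.* Insert a neck $N\times[0,4L]$ in both manifolds, with $L$ large. Extend the neck coordinate $r$ by $0$ on $A$ and by $4L$ on $V$ and $C$. There is a constant $\kappa>0$, independent of $L$, such that $\mathrm{scal}\ge\kappa$ on $A$, on $C$ and on the neck, and in case (b) also on $V$. Outside $A$ the two flat bundles are identified and $\nabla_s$ is constant.

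*Step 1: comparing orientations.* Choose a smooth function $\theta(r)$ that equals $\pi/2$ near $r=0$, vanishes for $r\ge L$, and has $|\theta'|\le2/L$. For spinors $\psi$ on $X$ and $\chi$ on $Z$, set
$$R(\psi,\chi)=(\cos\theta\,\psi+\sin\theta\,\chi,\ -\sin\theta\,\psi+\cos\theta\,\chi),\qquad \Gamma(\psi,\chi)=(d\theta\cdot\chi,\,-d\theta\cdot\psi).$$
Over $A$ the map $R$ interchanges the two spinors, up to sign. So it takes a pair twisted by $(E_1,E_0)$ to a pair twisted by $(E_0,E_1)$, and
$$R^{-1}(D_0^X\oplus D_1^Z)R=D_1^X\oplus D_0^Z+\Gamma.$$
Transport along $D_1^X\oplus D_0^Z+\lambda\Gamma$, $0\le\lambda\le1$, followed by conjugation by $R$, defines a bijection $U$ from orientations of $D_1^X\oplus D_0^Z$ to those of $D_0^X\oplus D_1^Z$. We claim that
$$U(\mathfrak o_1^X\oplus\mathfrak o_0^Z)=\mathfrak o_0^X\oplus\mathfrak o_1^Z.\tag{3}$$

This claim implies the proposition. Indeed, the same construction gives bijections $U_s$ from orientations of $\mathbf D_s^X\oplus\mathbf D_0^Z$ to those of $\mathbf D_0^X\oplus\mathbf D_s^Z$. They are continuous in $s$, so they commute with transport. For $s=0$, the path in $\lambda$ is conjugation by the rotation through the angle $\lambda\theta$, so $U_0$ is the identity. Transporting $(\mathfrak o_0^X)^{\oplus k}\oplus(\mathfrak o_0^Z)^{\oplus k}$ to $s=1$ on both sides gives
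$$\varepsilon(X)\,U_1\big((\mathfrak o_1^X)^{\oplus k}\oplus(\mathfrak o_0^Z)^{\oplus k}\big)=\varepsilon(Z)\,\big((\mathfrak o_0^X)^{\oplus k}\oplus(\mathfrak o_1^Z)^{\oplus k}\big).$$
The sum of $k$ copies of (3) now yields $\varepsilon(X)=\varepsilon(Z)$.

In case (b), all four orientations in (3) are canonical. The Dirac operators are bounded below by $\sqrt\kappa/2$ in $L^2$, while $|\Gamma|\le2/L$. For large $L$ the path defining $U$ therefore consists of invertible operators, and (3) follows. Assume from now on that we are in case (a).

*Step 2: a uniform estimate.* There is a constant $c_1$ such that, for all large $L$ and all $a\in\Omega^1(X;\ell)$,
$$\sup|a|\le c_1\sup|(d^*+d^+)a|.\tag{4}$$
Otherwise there are forms of supremum norm one, on manifolds with $L\to\infty$, whose images under $d^*+d^+$ tend uniformly to zero. Centre them at points of maximum norm. By interior elliptic estimates, a subsequence converges to a nonzero bounded solution of $(d^*+d^+)a=0$. The limit is defined on $N\times\mathbb R$, or on $A$ or $V$ with a cylindrical end attached.

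On the cylinder the operator is $\partial_r$ plus a self-adjoint elliptic operator with kernel $H^0(N;\ell)\oplus H^1(N;\ell)=0$. So bounded solutions vanish on $N\times\mathbb R$ and decay exponentially on an end. In the latter case Stokes' theorem gives $\int da\wedge da=0$, and hence $da=0$.

By the Mayer–Vietoris sequence, $A$ and $V$ have no cohomology with coefficients in $\ell$. Thus $a=dv$ for a harmonic section $v$ of $\ell$. Along the end, $v$ converges to a parallel section over $N$, which must be zero. The maximum principle gives $v=0$, a contradiction.

*Step 3: cutting off the nonlinear term.* Choose $\beta(r)\in[0,1]$ that vanishes for $r\le3L$, equals $1$ near $r=4L$, and has $|\beta'|\le2/L$. Put $\beta_\mu=1-\mu+\mu\beta$ and
$$\mathcal F_{\mu,\lambda}(\psi,\chi)=(D_1^X\psi+\beta_\mu a\cdot\psi,\ D_0^Z\chi)+\lambda\Gamma(\psi,\chi),$$
where $d^*a=0$ and $d^+a=\beta_\mu q(\psi)$ on $X$. Define $\mathcal F'_{\mu,\lambda}$ in the same way with the subscripts of the Dirac operators interchanged. When $\mu=1$, the nonlinear term is supported in $\{r\ge3L\}$ and depends only on the values of $\psi$ there. Since $R$ is the identity on that region,
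$$\mathcal F_{1,1}=R^{-1}\mathcal F'_{1,0}R.$$
We will use the homotopies
$$\mathcal F_{0,0}\simeq\mathcal F_{1,0}\simeq\mathcal F_{1,1},\qquad \mathcal F'_{1,0}\simeq\mathcal F'_{0,0},\tag{5}$$
each of which varies one parameter.

Let $b=1+\max(0,-\frac12\min_V\mathrm{scal})$ and
$$\mathcal M(\psi,\chi)=\max\Big\{\sup_{r\le L}(|\psi|^2+|\chi|^2),\ \sup_X|\psi|^2,\ \sup_Z|\chi|^2\Big\}.$$
The function $\mathcal M$ is preserved by $R$. We show that, for large $L$, no map in (5) has a zero with $\mathcal M=b$.

Suppose there is such a zero. By (4), $|a|$ is bounded independently of $L$, so for large $L$ we have $c_0|d\beta_\mu||a|<\kappa/2$. Away from the support of $\lambda\Gamma$, the spinor $\psi$ satisfies (2) with $\beta_\mu$ in place of $\beta$. A positive local maximum of $|\psi|^2$ in that region must therefore lie in $V$, and its value is at most $b-1$. If $\lambda=0$, then also $\chi=0$, so $\mathcal M\le b-1$. This deals with the first and last homotopies.

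Now let $\mu=1$. On $L\le r\le3L$, both $v=|\psi|^2$ and $v=|\chi|^2$ satisfy $\Delta v+\frac\kappa2v\le0$ and $v\le b$. Put $\nu=\sqrt{\kappa/2}$. Comparison with $b\cosh(\nu(r-2L))/\cosh(\nu L)$ shows that both are at most $\delta=b/\cosh(\nu L)$ at $r=2L$.

On $r\le2L$ the pair $(\psi,\chi)$ solves a Dirac equation twisted by a flat metric connection, because $\lambda\Gamma$ comes from adding $\lambda\,d\theta$ times a constant skew matrix to the connection. The maximum principle now gives:

- $|\psi|^2+|\chi|^2\le2\delta$ on $r\le2L$;
- $|\chi|^2\le\delta$ on the rest of $Z$;
- $|\psi|^2\le\max(\delta,b-1)$ on the rest of $X$.

For large $L$ this contradicts $\mathcal M=b$.

Fix such an $L$. The zeros with $\mathcal M\le b$ are bounded in $W^{1,6}$, so the degree on $\{\mathcal M<b\}$ is defined and is constant along (5). This set contains all zeros of $\mathcal F_{0,0}$ and of $\mathcal F'_{0,0}$. By Lemma 2.1, these two maps have positive degree for the orientations $\mathfrak o_1^X\oplus\mathfrak o_0^Z$ and $\mathfrak o_0^X\oplus\mathfrak o_1^Z$ respectively. This proves (3). ∎

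## 3. The sign for prism manifolds

In this section $Y$ is a metacyclic prism manifold. By the classification of spherical space forms [23, §6.2], $Y=S^3/G$ with
$$G=\langle x,y\mid x^m=y^{4n}=1,\ yxy^{-1}=x^{-1}\rangle,$$
where $m\ge3$ is odd and $\gcd(m,n)=1$. The action on $S^3\subset\mathbb C^2$ is given by
$$x=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad y=\begin{pmatrix}0&\omega\\\omega&0\end{pmatrix},\qquad \zeta=e^{2\pi i/m},\quad\omega=e^{2\pi i/4n}.$$
Define $\varphi_Y\colon G\to Q_{4m}$ by $\varphi_Y(x)=e^{4\pi i/m}$ and $\varphi_Y(y)=j$.

We regard homomorphisms on $G$ as homomorphisms on $\pi_1(S^1\times Y)$ that are trivial on the circle. Such a homomorphism to $\mathrm{Pin}(2)$ is admissible whenever its image is not contained in $S^1$, because the corresponding double cover of $Y$ is a rational homology sphere.

A spin structure on $S^1\times Y$ is *periodic* if it is pulled back from $Y$, and *antiperiodic* otherwise. In the two cases, spinors are periodic or antiperiodic functions of the circle coordinate $t$ with values in the spinors on $Y$.

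**Proposition 3.1.** *Let $\mathfrak s$ be a spin structure on $Z=S^1\times Y$, with either orientation.*

1. *If $\mathfrak s$ is antiperiodic, then $\varepsilon(Z,\mathfrak s,\varphi)=1$ for every odd $m'\ge3$ and every admissible $\varphi\colon G\to Q_{4m'}$.*
2. *If $\mathfrak s$ is periodic, then $\varepsilon(Z,\mathfrak s,\varphi_Y)=-1$.*

*Proof.* Use the product of a circle with the round metric, and a map to $K$ that factors through a map $u\colon Y\to K$. Both $\mathfrak o_i$ are canonical. We have $\mathbf D_s=\partial_t+\mathbf A_s$, where $\mathbf A_s$ is the real self-adjoint Dirac operator on $Y$ twisted by $u^*\nabla_s$. Moreover
$$\|\mathbf D_s\psi\|^2=\|\partial_t\psi\|^2+\|\mathbf A_s\psi\|^2.$$
In the antiperiodic case every $\mathbf D_s$ is invertible, which proves the first statement.

In the periodic case $\mathbf D_s$ is invertible on spinors with mean zero in $t$, and equals $\mathbf A_s$ on spinors constant in $t$. Hence $\varepsilon=(-1)^{\mathrm{sf}}$, where $\mathrm{sf}$ is the spectral flow of $\mathbf A_s$. The complexification of $\mathbf A_s$ is the usual Dirac operator twisted by $u^*E$, viewed as a complex bundle of rank $2k$. Its complex spectral flow is also $\mathrm{sf}$.

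We compute this by the index theorem of Atiyah, Patodi and Singer [1] on $[0,1]\times Y$. The interior term is the integral over $Y$ of the pullback of the Chern–Simons 3-form of the path $\nabla_s$. That form is closed on $K$, since $\nabla_0$ and $\nabla_1$ are flat. It is exact since $H^3(K;\mathbb R)=0$, so the integral vanishes. Therefore
$$\mathrm{sf}=\pm k\big(\xi(\rho_1\varphi_Y)-\xi(\rho_0\varphi_Y)\big),\tag{6}$$
where $\xi(\alpha)$ is half the eta invariant of the round Dirac operator on $Y$ twisted by the unitary representation $\alpha$.

A spin structure on $Y$ corresponds to a character $\det^{1/2}$ of $G\subset U(2)$ whose square is the determinant. Donnelly's equivariant index formula [11] gives the following equality of real numbers; see also [6]:
$$\xi(\alpha)=\pm\frac1{|G|}\sum_{g\ne1}\operatorname{tr}\alpha(g)\,\frac{\det^{1/2}(g)}{\det(1-g)}.$$
The sign is independent of $\alpha$. There is no integer correction, because the formula is applied to a 4-ball with an invariant metric of positive scalar curvature, where the index is zero.

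Both $\rho_1\varphi_Y$ and $\rho_0\varphi_Y$ have trace zero outside $\langle x,y^2\rangle$. For $g=x^ay^{2b}$, put $z=\zeta^a$ and $w=\omega^{2b}$. The eigenvalues of $g$ are $wz^{\pm1}$. For either spin structure, $\det^{1/2}(g)=\det(y)^b=(-1)^bw$. The difference of the two traces is $(-1)^b(z-z^{-1})^2$. Up to sign, the difference of $\xi$-invariants in (6) is therefore
$$\Xi=\frac1{4mn}\sum_{z^m=1,\,z\ne1}(z-z^{-1})^2\sum_{w^{2n}=1}\frac{w}{(1-wz)(1-wz^{-1})}.$$
We have the identities
$$\frac{(z-z^{-1})w}{(1-wz)(1-wz^{-1})}=\frac1{1-wz}-\frac1{1-wz^{-1}},\qquad\sum_{w^{2n}=1}\frac1{1-wz}=\frac{2n}{1-z^{2n}}.$$
They give
$$\Xi=-\frac1{2m}\sum_{z^m=1,\,z\ne1}(z-z^{-1})\,\frac{z^n+z^{-n}}{z^n-z^{-n}}.$$

Since $m$ is odd, there is an odd integer $e$ with $0<e<m$ and $en\equiv\pm1\pmod m$. Substitute $v=z^n$, so that $z=v^{\pm e}$. Then
$$\Xi=\mp\frac1{2m}\sum_{v^m=1,\,v\ne1}\big(v^e+2v^{e-2}+\dots+2v^{2-e}+v^{-e}\big).$$
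Each exponent is odd and less than $m$ in absolute value, so each power of $v$ sums to $-1$. The coefficients add up to $2e$. Thus $\Xi=\pm e/m$, and (6) gives $m\cdot\mathrm{sf}=\pm ke$. Both $k$ and $e$ are odd, so the spectral flow is odd. ∎

## 4. Extending twists along spheres

In this section $M$ is a closed oriented 3-manifold. The *twist* along an embedded 2-sphere is supported in a collar $S^2\times I$, where it rotates the spheres through one full turn about an axis. We write $M_g=M\times I/(z,1)\sim(g(z),0)$ for the mapping torus of $g$.

Write $M$ as the union of a multiply punctured 3-sphere $P$, punctured irreducible manifolds $Y_1^\circ,\dots,Y_l^\circ$ with $Y_i\ne S^3$, and some copies of $S^2\times I$. Let $\tau_i$ be the twist along a sphere in the interior of $P$ parallel to $\partial Y_i^\circ$. For $\mathcal I\subset\{1,\dots,l\}$, put $\tau_{\mathcal I}=\prod_{i\in\mathcal I}\tau_i$.

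Choose a ball $B^3\subset P$ with centre $p$, outside the boundary collars that contain these twists. Let $M^\circ=M-\operatorname{int}B^3$, and let $\tau_\partial$ be the twist along a sphere parallel to $\partial M^\circ$. We need four known facts.

**(T1)** An orientation-preserving diffeomorphism that induces the trivial outer automorphism of $\pi_1M$ is isotopic to a product of twists along spheres parallel to components of $\partial P$. See [20], [15, Proposition 2.1] and [9, §2]. This uses geometrization.

**(T2)** Twists have order at most two up to isotopy. On a punctured 3-sphere, the product of the twists along all boundary spheres is isotopic to the identity rel boundary; one sees this by rotating about a circle through the punctures. Consequently $\tau_{\mathcal I}$ is isotopic to the twist along one sphere enclosing exactly the $Y_i^\circ$ with $i\in\mathcal I$. Also, $\tau_\partial\tau_{\mathcal I}$ is isotopic rel $\partial M^\circ$ to $\tau_{\mathcal I^c}$, where $\mathcal I^c$ is the complementary set.

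**(T3)** If $Y_i$ is a lens space, then $\tau_i$ is isotopic to the identity by an isotopy supported near $Y_i^\circ$. The isotopy comes from the circle action $(z_1,z_2)\mapsto(e^{i\theta}z_1,z_2)$, with the puncture placed on its fixed circle.

**(T4)** (Hendriks [16]; see also [7].) Suppose that the twist along a separating sphere in a closed oriented 3-manifold is homotopic to the identity. Then, on one side of the sphere, every prime summand either is $S^1\times S^2$ or has finite fundamental group with cyclic Sylow 2-subgroup.

We begin with two lemmas. The first moves a pseudo-isotopy off a ball, and the second records the effect of a twist on spin structures.

**Lemma 4.1.** *Suppose that $M$ is a nontrivial connected sum and that $\tau_{\mathcal I}$ is smoothly (resp. topologically) pseudo-isotopic to the identity. Then $\tau_{\mathcal I}$ or $\tau_{\mathcal I^c}$ is smoothly (resp. topologically) pseudo-isotopic to the identity of $M^\circ$ rel boundary.*

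*Proof.* Let $F$ be the pseudo-isotopy, taken to be a product near its ends. In the topological case, handle straightening for 1-handles [12, §8.1] lets us assume that $F$ is a diffeomorphism near $p\times I$.

Since $\tau_{\mathcal I}$ acts trivially on $\pi_1(M,p)$, the arc $F(p\times I)$ projects to a central loop in $M$. A nontrivial free product has trivial centre. So this arc is homotopic rel endpoints to $p\times I$, and in dimension four it is therefore isotopic to it.

By uniqueness of tubular neighbourhoods, we may assume that $F$ acts on $B^3\times I$ by a loop in $SO(3)$. If this loop is trivial, we can make $F$ the identity on $B^3\times I$. Otherwise we first compose $F$ with the isotopy from the identity to $\tau_\partial$ that turns $B^3$ once, and then use (T2). ∎

**Lemma 4.2.** *Let $g$ be a diffeomorphism of $M$ that agrees with $\tau_{\mathcal I}$ near $P$, and let $p_i\in\partial Y_i^\circ$. Give the circles $p\times S^1$ and $p_i\times S^1$ in $M_g$ their product framings. A spin structure on $M_g$ induces the same spin structure on these two framed circles if and only if $i\notin\mathcal I$.*

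*Proof.* Join $p$ to $p_i$ by an arc in $P$ that crosses the support of $\tau_i$ along the axis of rotation and misses the other twists. The arc is fixed by $g$, so it sweeps out an annulus in $M_g$. Relative to the product framings, the normal bundle of the annulus has Euler number $\pm1$ if $i\in\mathcal I$, and $0$ otherwise. ∎

The main step is the following proposition.

**Proposition 4.3.** *If $\tau_{\mathcal I}$ is smoothly pseudo-isotopic to the identity of $M^\circ$ rel boundary, then $Y_i$ is a lens space for every $i\in\mathcal I$.*

*Proof.* Put $f=\tau_{\mathcal I}$. Extending the pseudo-isotopy by the identity shows that $f$ is homotopic to the identity on $M\#T^3$. Apply (T4) to the sphere provided by (T2). The side containing $T^3$ is excluded. By geometrization, each $Y_i$ with $i\in\mathcal I$ is therefore a lens space or a metacyclic prism manifold. Suppose, for a contradiction, that $1\in\mathcal I$ and that $Y=Y_1$ is a metacyclic prism manifold.

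If $b_1(M)>0$, the homomorphism induced by $\varphi_Y$ on $S^1\times M$ is not admissible. We remedy this by introducing a monodromy. Choose an isotopy of $Y$, starting at the identity, that carries a neighbourhood of the ball $Y-Y^\circ$ around a loop representing $y$ and returns it pointwise to itself. Let $h$ be the final diffeomorphism, restricted to $Y^\circ$ and extended by the identity to $M$.

The isotopy identifies the mapping torus $A$ of $h|_{Y^\circ}$ with the exterior in $Z=S^1\times Y$ of the graph $\gamma$ of that loop. Thus
$$Z=A\cup_NC,\qquad C=S^1\times D^3,\qquad N=S^1\times S^2.$$
Since $\varphi_Y(\gamma)=j$, we can induce $\varphi_Y$ by a map $Z\to K$ whose restriction to $C$ is the projection to $S^1=c$. The circle $\gamma$ has codimension three. By the construction of Gromov and Lawson [14], $Z$ has a metric of positive scalar curvature that is a product near $N$.

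Now let $g$ be $h$ or $hf$. Both restrict to $h$ on $Y^\circ$, so
$$M_g=A\cup_NV_g,$$
where $V_g$ is the mapping torus of $g$ on $M-\operatorname{int}Y^\circ$. Extend the map $A\to K$ over $V_g$ by the bundle projection to $c$. Let $\varphi_g$ be the induced homomorphism.

On each of $N$, $C$ and $V_g$, the line bundle $\ell$ is trivial on the fibre and has holonomy $-1$ around the base. The monodromies act trivially on real cohomology. By the Wang sequence, these three spaces have no cohomology with coefficients in $\ell$. The same holds for $Z$, so by Mayer–Vietoris it holds for $A$ and for $M_g$. Thus $\varphi_g$ is admissible, and Proposition 2.3(a) applies.

A spin structure $\mathfrak s$ on $M_g$ restricts to $A$ and then extends uniquely to a spin structure $\bar{\mathfrak s}$ on $Z$. We conclude that
$$\varepsilon(M_g,\mathfrak s,\varphi_g)=\varepsilon(Z,\bar{\mathfrak s},\varphi_Y).\tag{7}$$

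The pseudo-isotopy induces an orientation-preserving diffeomorphism $\Phi\colon M_{hf}\to M_h$. It is the identity on the fibre $M\times0$ and on $B^3\times S^1$. These subsets carry the fundamental group, so $\varphi_h\Phi_*=\varphi_{hf}$. The manifold $M_h$ is spin, because both spin structures on $N$ extend over the product $V_h$. Choose a spin structure $\mathfrak s$ on it, and let $\mathfrak s'=\Phi^*\mathfrak s$. By (7) and diffeomorphism invariance,
$$\varepsilon(Z,\bar{\mathfrak s},\varphi_Y)=\varepsilon(Z,\bar{\mathfrak s}',\varphi_Y).$$

The structures $\mathfrak s$ and $\mathfrak s'$ agree on the fibre and on the framed circle $p\times S^1$. Near $P$, the map $h$ is the identity and $hf$ is $\tau_{\mathcal I}$. By Lemma 4.2, the two structures therefore differ on the framed circle $p_1\times S^1\subset A$. So $\bar{\mathfrak s}$ and $\bar{\mathfrak s}'$ are distinct spin structures on $S^1\times Y$ that agree on $Y$. One is periodic and the other is antiperiodic. This contradicts Proposition 3.1. ∎

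**Theorem 4.4.** *Smoothly pseudo-isotopic diffeomorphisms of a closed orientable 3-manifold $M$ are isotopic. Moreover, $\tau_{\mathcal I}$ is smoothly pseudo-isotopic to the identity if and only if at least one of $\mathcal I$ and $\mathcal I^c$ indexes only lens spaces.*

*Proof.* We prove the second statement first. By (T2), $\tau_{\mathcal I}$ and $\tau_{\mathcal I^c}$ are isotopic on $M$. If either set indexes only lens spaces, then both maps are isotopic to the identity by (T3). Conversely, suppose that $\tau_{\mathcal I}$ is smoothly pseudo-isotopic to the identity. If $\mathcal I$ or $\mathcal I^c$ is empty there is nothing to prove. Otherwise $M$ is a nontrivial sum, and Lemma 4.1 and Proposition 4.3 give the conclusion.

For the first statement it suffices to consider a diffeomorphism $f$ that is smoothly pseudo-isotopic to the identity. It preserves orientation and induces the trivial outer automorphism. By (T1) and (T2), $f$ is isotopic to some $\tau_{\mathcal I}$ composed with the twists in some subset of the pieces $S^2\times I$.

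The twist along a sphere $S$ changes every spin structure on $M$ by the class in $H^1(M;\mathbb Z/2)$ dual to $S$. These classes vanish for separating spheres, and they are independent for the pieces $S^2\times I$. Since $f$ is pseudo-isotopic to the identity, it preserves spin structures. So the subset is empty, and $f$ is isotopic to $\tau_{\mathcal I}$. By the first paragraph, $f$ is isotopic to the identity. ∎

The proof does not use the theorem of Friedman and Witt, and so it also gives a new proof that their twists are not isotopic to the identity.

**Corollary 4.5.** *The twist along the summing sphere of $M\#-M$ extends to a diffeomorphism of $M^\circ\times I$ if and only if every prime summand of $M$ is a lens space or $S^1\times S^2$.*

*Proof.* Place the twist in $M^\circ\times1$. An extension is then a pseudo-isotopy rel boundary from the identity to $\tau_\partial$. By (T2), $\tau_\partial$ is isotopic rel boundary to $\tau_1\cdots\tau_l$. Now apply Proposition 4.3 and (T3). ∎

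## 5. Extending homeomorphisms and exotic products

We keep the notation of Section 4. A topological pseudo-isotopy from the identity to $f$ gives a homeomorphism $M_f\cong S^1\times M$. In the smooth category we have the following rigidity statement.

**Proposition 5.1.** *Suppose that each of $\mathcal I$ and $\mathcal I^c$ indexes a summand that is not a lens space, and let $f=\tau_{\mathcal I}$. Then $M_f$ is not diffeomorphic to the product of a circle with a 3-manifold.*

*Proof.* We have $\pi_1M_f=\mathbb Z\times\pi_1M$, and the first factor is the centre. If $M_f$ were a product, its circle factor would generate this centre. Rotation of that factor would then lift to a smooth flow on the infinite cyclic cover $M\times\mathbb R$. After reversing time if necessary, the time-one map of the flow is the deck transformation $T(z,t)=(f^{-1}(z),t+1)$.

The generating vector field is $T$-invariant, so its $\mathbb R$-component is bounded. Multiply the field by a smooth function of $t$ that is $0$ for $t\le0$ and $1$ for $t\ge1$. The new field is complete. Its time-one map is the identity for $t\le0$ and equals $T$ for large $t$. After rescaling intervals, this is a smooth pseudo-isotopy from the identity to $f^{-1}$, contrary to Theorem 4.4. ∎

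We need only the following consequence of the work of Kwasik and Schultz.

**Theorem** ([19]). *There are metacyclic prism manifolds $Y_1,Y_2$ such that the twist along the summing sphere of $M_0=Y_1\#Y_2$ is topologically pseudo-isotopic to the identity.*

**Theorem 5.2.** *Let $M_0$ be any such manifold.*

1. *For every closed oriented 3-manifold $M'$, the manifold $S^1\times(M_0\#M')$ has a smooth structure that is not diffeomorphic to any product of a circle with a 3-manifold.*
2. *For every $r\ge1$, the manifold $S^1\times\#^rM_0$ has at least $r+1$ pairwise non-diffeomorphic smooth structures, each admitting positive scalar curvature.*

*Proof.* By Lemma 4.1, after renumbering, $\tau_1$ is topologically pseudo-isotopic to the identity of $M_0^\circ$ rel boundary. The pseudo-isotopy extends by the identity over any 3-manifold containing $M_0^\circ$. So the mapping torus of $\tau_1$ on $M_0\#M'$ is homeomorphic to $S^1\times(M_0\#M')$. The first part now follows from Proposition 5.1.

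For the second part, let $M=\#^rM_0$, with prime summands $Y_1,\dots,Y_{2r}$. For $0\le a\le r$, let $X_a$ be the mapping torus of the diffeomorphism that performs the above twist in each of the first $a$ copies of $M_0^\circ$. This diffeomorphism is $\tau_{\mathcal I}$ for a set $\mathcal I$ with $a$ elements. Every $X_a$ is homeomorphic to $S^1\times M$. It is spin, because separating twists preserve spin structures.

By [14], $M$ has a metric $g_0$ of positive scalar curvature in which each sphere $\partial Y_i^\circ$, together with the support of $\tau_i$, lies in a round cylinder. On each twisting cylinder, pull back $g_0$ by the twist through the angle $2\pi t$. This partial twist is an isometry near both ends of its collar. We obtain a path $g_t$ of metrics of positive scalar curvature from $g_0$ to $\tau_{\mathcal I}^*g_0$, which we reparametrize to be constant near its ends. For large $\Lambda$, the metric $g_t+\Lambda^2dt^2$ on $X_a$ has positive scalar curvature. It is a product near each $S^1\times Y_i^\circ$.

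It remains to recover $a$ from the smooth manifold $X_a$. Write $G_i=\pi_1Y_i$, so that
$$\pi_1X_a=\mathbb Z\times(G_1*\dots*G_{2r}).$$
The centre is $\mathbb Z$, and the $G_i$ represent the conjugacy classes of maximal finite subgroups. Fix a spin structure $\mathfrak s$ on $X_a$. Call such a conjugacy class *negative* if, for some odd $m\ge3$, there is an admissible $\varphi\colon\pi_1X_a\to Q_{4m}$ such that:

- $\varphi$ kills the centre and the maximal finite subgroups in all other classes;
- $\varepsilon(X_a,\mathfrak s,\varphi)=-1$.

The number of negative classes is a diffeomorphism invariant of $(X_a,\mathfrak s)$.

For the class of $G_i$, the first condition says that $\varphi$ factors through the projection to $G_i$. The other summands are rational homology spheres. So $\varphi$ is admissible exactly when its image is not contained in $S^1$. It is induced by a map to $K$ that is constant outside $A=S^1\times Y_i^\circ$, with value in $c$. Apply Proposition 2.3(b) with $Z=S^1\times Y_i$, and then Proposition 3.1. We find that the class of $G_i$ is negative if and only if $\mathfrak s$ is periodic on $S^1\times Y_i^\circ$.

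By Lemma 4.2, the set of such $i$ is either $\mathcal I$ or $\mathcal I^c$. Thus every spin structure on $X_a$, with either orientation, has $a$ or $2r-a$ negative classes. Since $0\le a\le r$, this determines $a$. ∎

Since sphere twists have order at most two, each of these exotic manifolds is double covered by the standard smooth $S^1\times M$. Our arguments use orientability in (T1) and in the choice of spin structures, and they leave the non-orientable case of Theorem 4.4 open.
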